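\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Non-symplectic automorphisms and holonomy $\Spin(7)$]{Non-symplectic automorphisms of hyperk\"ahler fourfolds and compact manifolds with holonomy $\Spin(7)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use non-symplectic automorphisms of irreducible holomorphic symplectic fourfolds to construct compact manifolds with holonomy $\Spin(7)$. These automorphisms preserve a parallel Cayley form. We show that the quotient can be desingularized within $\Spin(7)$-geometry when the isotropy comes from automorphisms of order three fixing curves, or from real structures. The Fano varieties of lines on a family of cubic fourfolds give a manifold with $(b_2,b_3,b_4)=(10,6,98)$, and a generalized Kummer fourfold gives one with $(b_2,b_3,b_4)=(1,2,36)$. Products of $K3$ surfaces give ninety more, including manifolds whose Euler characteristic or signature is zero or negative.
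\end{abstract}

\maketitle

\section{Introduction}

One of the reasons for classifying non-symplectic automorphisms is that they produce new manifolds with special holonomy. For $K3$ surfaces, Nikulin's list of involutions is the input for the Calabi--Yau threefolds of Borcea and Voisin \cite{voisin} and for the $G_2$-manifolds of Kovalev and Lee \cite{kl}.

For irreducible holomorphic symplectic (IHS) manifolds of higher dimension, the classification is now well developed. Automorphisms of odd prime order were studied by Boissi\`ere--Camere--Sarti \cite{bcs} on fourfolds of $K3^{[2]}$-type, by Camere--Cattaneo \cite{cc} on all manifolds of $K3^{[n]}$-type, and by Brandhorst--Cattaneo \cite{bc} on the known deformation types. Fewer applications have been found. Involutions of fourfolds yield Calabi--Yau fourfolds \cite{cgm}, and free actions yield Enriques manifolds \cite{bns}, \cite{os}. But a non-symplectic automorphism of odd order on a fourfold does not preserve the holomorphic volume form, so no Calabi--Yau manifold is birational to the quotient.

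In this paper we show that such automorphisms lead instead to the exceptional holonomy group $\Spin(7)$. If $\omega$ is an invariant Ricci-flat K\"ahler form and $\eta$ is the normalized symplectic form, then
\[\Phi=\tfrac12\left(\eta\wedge\bar\eta-\omega^2\right)\]
defines a $\Spin(7)$-structure. This form does not see the phase of $\eta$, and it is unchanged by complex conjugation. We call a finite group of holomorphic and antiholomorphic automorphisms \emph{admissible} if each non-trivial stabilizer of a point is generated either by an antiholomorphic involution, or by a non-symplectic automorphism of order three whose fixed locus is a curve near that point. After recalling some results of Joyce in Section \ref{sec:prelim}, we prove the following in Sections \ref{sec:quotient} and \ref{sec:existence}.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be an admissible group acting on an IHS fourfold $X$. Assume that $\Gamma$ contains a non-symplectic holomorphic automorphism and is generated by the stabilizers of points. Then $X/\Gamma$ has a desingularization $M$ which is a compact, simply connected $8$-manifold admitting metrics with holonomy exactly $\Spin(7)$.
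\end{theorem}

The desingularization is not holomorphic. Transversally to a fixed curve the quotient has the terminal singularity $\frac13(1,2,2)$. Conjugating two normal coordinates turns it into $\frac13(1,1,1)$, which has a crepant resolution, and this is exactly the complex structure selected by $\Phi$.

Section \ref{sec:examples} contains the applications. The first one uses an automorphism from the classification for $K3^{[2]}$-type. We set $\xi=e^{2\pi i/3}$.

\begin{theorem}\label{thm:cubic}
Let $Y\subset\IP^5$ be a smooth cubic fourfold whose equation is invariant under $\sigma=\mathrm{diag}(1,1,1,\xi,\xi,\xi^2)$, and let $F(Y)$ be its Fano variety of lines. Then $F(Y)/\langle\sigma\rangle$ has a desingularization with holonomy $\Spin(7)$ and $(b_2,b_3,b_4)=(10,6,98)$.
\end{theorem}

The second one combines a free automorphism with a real structure.

\begin{theorem}\label{thm:kummer}
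There is a quotient of a generalized Kummer fourfold by the symmetric group $\mathfrak S_3$ which has a desingularization with holonomy $\Spin(7)$ and $(b_2,b_3,b_4)=(1,2,36)$.
\end{theorem}

The construction also applies to products of two $K3$ surfaces.

\begin{theorem}\label{thm:products}
For all integers $2\le a\le10$ and $1\le l\le10$ there is a compact manifold $M_{a,l}$ with holonomy $\Spin(7)$ and
\[b_2=0,\qquad b_3=a(l-1)+11,\qquad b_4=134+a+4l(9-a).\]
These ninety triples are distinct. The manifold $M_{10,l}$ has Euler characteristic $144-24l$ and signature $64-8l$. In particular, for a compact manifold with holonomy $\Spin(7)$ each of these two invariants can be zero, and each can be negative.
\end{theorem}

Compact manifolds with holonomy $\Spin(7)$ were first obtained by Joyce, from quotients of tori \cite{j96}, \cite{jbook} and from Calabi--Yau orbifolds with an antiholomorphic involution fixing isolated points \cite{j99}; see also \cite{clancy}, \cite{lee}, \cite{dy}, \cite{bazaikin}. To our knowledge, Theorems \ref{thm:cubic} and \ref{thm:kummer} give the first examples constructed from IHS fourfolds. We also know of no earlier example with $b_4$ as small as $36$, or with non-positive Euler characteristic, although we have not checked every entry of the published tables.

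The analytic part has close precedents. Resolving with respect to several complex structures is an idea of Joyce \cite{j99}. Joyce and Karigiannis \cite{jk} resolved $G_2$-orbifolds along real loci. Majewski \cite{majewski} has developed a general resolution theory for $\Spin(7)$-orbifolds, subject to the vanishing of an obstruction, and has applied it to quotients of products, including products of $K3$ surfaces. Our Theorem \ref{thm:existence} overlaps with his work, and we do not claim the principle that such singularities can be resolved. We give a direct proof for our orbifolds, based on K\"ahler geometry and on Joyce's perturbation theorem. The method does not treat automorphisms with isolated fixed points or fixed surfaces.

\section{Preliminary notions}\label{sec:prelim}

\subsection{$\Spin(7)$-structures}
A $4$-form on an $8$-manifold is a \emph{Cayley form} if at each point it is linearly equivalent to $\frac12\omega_0^2+\re(dz_1\wedge\dots\wedge dz_4)$, where $\omega_0$ is the standard K\"ahler form of $\IC^4$. It determines a metric and an orientation. If it is closed, the metric is Ricci-flat with holonomy contained in $\Spin(7)$.

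\begin{theorem}[{\cite[Theorems A and B]{j96}, as stated in \cite[\S2]{j99}}]\label{thm:joyce}
For every $C>0$ there exist $t_0,K>0$ with the following property. Let $0<t\le t_0$, let $\Psi$ be a Cayley form on a compact $8$-manifold, and let $\phi$ be a $4$-form with $d\Psi+d\phi=0$. Suppose that, for the metric of $\Psi$,
\[\|\phi\|_{L^2}\le Ct^{9/2},\qquad\|d\phi\|_{L^{10}}\le Ct,\]
the injectivity radius is at least $t/C$, and the curvature has norm at most $Ct^{-2}$. Then there is a closed Cayley form $\tilde\Psi$ with $\|\tilde\Psi-\Psi\|_{C^0}\le Kt^{1/2}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem C]{j96}, \cite[\S10.6]{jbook}}]\label{thm:hol}
Let $\Psi$ be a closed Cayley form on a compact, simply connected manifold $M$. If the holonomy is $\Spin(7)$, then $3\sign(M)-\chi(M)=48$. Otherwise the holonomy lies in a conjugate of $\SU(4)\subset\Spin(7)$, so that $M$ has a K\"ahler form $\omega$ with $\int_M\omega^2\wedge\Psi>0$.
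\end{theorem}

There is a smooth $\mathrm{GL}_8(\IR)$-equivariant retraction $\Theta$ from a neighbourhood of the set of Cayley forms in $\Lambda^4(\IR^8)^*$ onto that set \cite[\S10.5]{jbook}. We put
\[\cN(\alpha)=\alpha-\Theta(\alpha).\]
To apply Theorem \ref{thm:joyce} we need a closed form $\alpha$ for which $\cN(\alpha)$ is small.

\subsection{Local models and estimates}\label{subsec:models}
We normalize $dd^c=\frac i2\partial\bar\partial$. Let $k\in\{2,3\}$, let $r$ be the radius on $\IC^k$, and for $t\ge0$ set
\[\rho=(r^{2k}+t^{2k})^{1/2k}.\]
Define $u_t(s)=s+v_t(s)$ by $su_t'(s)=(s^k+t^{2k})^{1/k}$ and $v_t(\infty)=0$. For $t>0$ the function $u_t(s)-t^2\log s$ is a smooth function of $s^k$. The form $\omega_{k,t}=dd^cu_t(r^2)$ extends to a K\"ahler form on the crepant resolution $\mathcal O_{\IP^{k-1}}(-k)$ of $\IC^k/\mu_k$, and $\omega_{k,t}^k=\omega_{k,0}^k$. These are the metrics of Eguchi--Hanson and Calabi \cite{calabi}.

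Consider a family of metrics $g_t$ with weight functions $\rho\ge t$. We say that it is \emph{bounded at scale $\rho$} if each point $x$ is the centre of a coordinate unit ball $B_x$ on which $\rho$ is comparable to $\rho(x)$, and on which $\rho(x)^{-2}g_t$ is uniformly positive and bounded with all its derivatives. All constants must be independent of $x$ and $t$. Such a family satisfies the conditions on curvature and injectivity radius in Theorem \ref{thm:joyce}. For a tensor $T$ and a positive function $\lambda$ we write
\[T=O(\lambda)\quad\text{if}\quad|\nabla^jT|\le C_j\lambda\rho^{-j}\ \text{ for all }j\ge0.\]
Changing $g_t$ by a term $O(\lambda)$, with $\lambda$ small, affects neither boundedness nor this notation. By homogeneity the metrics $\omega_{k,t}$ are bounded at scale $\rho$, and
\[v_t(r^2)=O(t^{2k}r^{2-2k})\quad\text{for }r\ge t.\]

\begin{lemma}\label{lem:defect}
Let $\alpha=O(1)$ be a Cayley form whose metric is uniformly equivalent to $g_t$. Let $x=O(\lambda)$ and $y=O(\mu)$ be $4$-forms, with $\lambda,\mu$ small. Then
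\begin{align*}
\cN(\alpha+x+y)&=\cN(\alpha+x)+O(\mu),\\
\cN(\alpha+x+y)&=\cN(\alpha+x)+\cN(\alpha+y)+O(\lambda\mu).
\end{align*}
\end{lemma}

\begin{proof}
Since $\cN(\alpha)=0$, the two error terms are $\int_0^1D\cN_{\alpha+x+sy}(y)\,ds$ and $\int_0^1\!\int_0^1D^2\cN_{\alpha+sx+s'y}(x,y)\,ds\,ds'$. The map $\cN$ commutes with parallel transport, so their derivatives are estimated by the chain rule.
\end{proof}

We will also use the relative Poincar\'e lemma. Let $\alpha$ be a closed form on a tubular neighbourhood of a compact submanifold $Z$, whose pullback to $Z$ is zero. Integration along normal geodesics gives a canonical primitive of $\alpha$, with $C^j$-norms bounded by those of $\alpha$. If $\alpha$ vanishes to order $m\ge0$ at the points of $Z$, this primitive vanishes to order $m+1$.

\section{Quotients by admissible groups}\label{sec:quotient}

In this section we describe the singularities of the quotient, define its desingularization and compute the topology of the latter. Let $X$ be a compact, simply connected hyperk\"ahler manifold of real dimension eight, not necessarily irreducible. Denote its K\"ahler forms by $\omega_I,\omega_J,\omega_K$ and put $\eta=\omega_J+i\omega_K$. Unless otherwise stated, the complex structure of $X$ is $I$.

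\subsection{The invariant Cayley form}

\begin{defi}\label{def:admissible}
A finite group $\Gamma$ of isometries of $X$ is \emph{admissible} if:
\begin{enumerate}
\item[(i)] each $\gamma\in\Gamma$ is holomorphic with $\gamma^*\eta\in\IC\eta$, or antiholomorphic with $\gamma^*\eta\in\IC\bar\eta$;
\item[(ii)] each non-trivial stabilizer $\Gamma_x$ is generated by an antiholomorphic involution, or by a non-symplectic automorphism of order three whose fixed locus has complex dimension one at $x$.
\end{enumerate}
\end{defi}

If $X$ is IHS, every finite group of holomorphic and antiholomorphic automorphisms is a group of isometries satisfying (i), for a suitable metric. Indeed, average a K\"ahler class over the group, with a minus sign for the antiholomorphic elements, and take the unique Ricci-flat metric in the resulting class. So the definition agrees with the one in the introduction.

We set
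\begin{equation}\label{eq:Phi}
\Phi=\tfrac12(\eta\wedge\bar\eta-\omega_I^2)=\tfrac12\omega_J^2+\re\left(\tfrac12(\omega_K+i\omega_I)^2\right).
\end{equation}
By the second expression $\Phi$ is a parallel Cayley form, and by the first it is $\Gamma$-invariant. This linear algebra is known: see \cite{bh} for the formula, and \cite{wang} for the corresponding statement on parallel spinors.

From now on $\Gamma$ is admissible. All non-trivial stabilizers have prime order, so the points with non-trivial stabilizer form a disjoint union of compact, connected, totally geodesic submanifolds. We call them \emph{strata}. A stratum is either a \emph{curve}, in which case we put $k=3$, or a \emph{real stratum}, in which case we put $k=2$. We now make its normal bundle $N$ into a complex bundle of rank $k$.

\smallskip
\emph{Curves.} Let $Z$ be a curve fixed by $\sigma$, with $\sigma^*\eta=\xi\eta$. The form $\eta$ pairs the eigenspace of $d\sigma$ for $1$ with the one for $\xi$, and the eigenspace for $\xi^2$ with itself. Thus
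\[TX|_Z=TZ\oplus N_1\oplus N_2,\]
where $N_j$ has rank $j$ and eigenvalue $\xi^j$. This splitting is parallel along $Z$, and $TZ\oplus N_1$ and $N_2$ are quaternionic lines. Write $\omega_I=\omega'+\omega''$ and $\eta=\eta'+\eta''$ accordingly. From $\eta'\wedge\bar\eta'=2\omega'^2$ and $\eta''\wedge\bar\eta''=2\omega''^2$ we obtain, along $Z$,
\begin{equation}\label{eq:flip}
\Phi=\tfrac12(\omega'-\omega'')^2+\re(\eta'\wedge\bar\eta'').
\end{equation}
This is the Cayley form of a parallel $\SU(4)$-structure on $TZ\oplus N$, where
\[N=N_1\oplus\overline{N_2}.\]
The automorphism $\sigma$ acts on $N$ as the scalar $\xi$. Elements of $\Gamma$ preserve these $\SU(4)$-structures up to conjugation.

\smallskip
\emph{Real strata.} Let $Z$ be fixed by an antiholomorphic involution $\tau$. Multiply $\eta$ by a phase so that $\tau^*\eta=\bar\eta$; this does not change $\Phi$, and it determines $J$ up to sign. Then $\tau$ is $J$-holomorphic and preserves the volume form $\frac12(\omega_K+i\omega_I)^2$. So $Z$ is a $J$-holomorphic surface, and we give $N$ the complex structure $J$. The involution acts on $N$ as $-1$.

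\subsection{The desingularization and its topology}
Let $U_Z$ be a tubular neighbourhood of a stratum $Z$, and let $\Gamma_Z$ be the subgroup preserving $Z$. If $Z$ is a curve, the unitary connection makes $N$ a holomorphic bundle, and we identify $U_Z$ with an open subset of $N$ by the exponential map. If $Z$ is real, we give $U_Z$ the complex structure $J$. In both cases $U_Z/\mu_k$ has a crepant resolution $\hat U_Z$, obtained by blowing up $Z$ and dividing by $\mu_k$. The exceptional divisor $E_Z$ is the bundle $\IP(N)$ of lines, and its normal bundle is $\mathcal O(-k)$. Put $h=c_1(\mathcal O(1))$.

The group $\Gamma_Z/\mu_k$ acts freely on $\hat U_Z$. Replacing each $U_Z/\Gamma_Z$ by the quotient of $\hat U_Z$, we obtain a compact manifold $M$ with a map $M\to X/\Gamma$. A form on $M$ is a $\Gamma$-invariant form on the complement of the strata which extends smoothly to each $\hat U_Z$. Cohomology is taken with real coefficients.

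\begin{prop}\label{prop:topology}
If $\Gamma$ is generated by the stabilizers of points, then $M$ is simply connected. In any case
\[H^j(M)\cong\Bigl(H^j(X)\oplus\bigoplus_Z\bigoplus_{i=1}^{k-1}H^{j-2i}(Z)\,h^i\Bigr)^\Gamma,\]
where $\gamma\in\Gamma_Z$ multiplies $h$ by $1$ or $-1$ according as it is linear or antilinear on $N$. Moreover,
\[\chi(M)=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\chi(X^\gamma)+\sum_{Z\bmod\Gamma}(k-1)\,\chi(Z/\Gamma_Z).\]
\end{prop}

\begin{proof}
By \cite{armstrong}, $\pi_1(X/\Gamma)$ is the quotient of $\Gamma$ by the subgroup generated by the stabilizers. The exceptional set $E\subset M$ is a bundle of projective spaces over the singular set $\Sigma\subset X/\Gamma$. Hence $\pi_1(M)=\pi_1(X/\Gamma)$ by van Kampen's theorem.

The space $X/\Gamma$ satisfies Poincar\'e duality over $\IR$ and $M\to X/\Gamma$ has degree one, so the pullback is injective. Comparing the sequences of the pairs $(M,E)$ and $(X/\Gamma,\Sigma)$ gives $H^j(M)/H^j(X/\Gamma)\cong H^j(E)/H^j(\Sigma)$. The Leray--Hirsch theorem gives the first formula. The second follows from the additivity of $\chi$.
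\end{proof}

\section{Existence of metrics with holonomy $\Spin(7)$}\label{sec:existence}

Different strata use different complex structures, so $M$ cannot be treated by a single Monge--Amp\`ere equation. We deform $\Phi$ separately for each curve and for each antiholomorphic involution, and then add the deformations.

Near each stratum we use a function $r$ comparable to the distance from it, and we define $\rho$ as in \S\ref{subsec:models}. Away from the strata $r$ and $\rho$ are comparable to $1$. Fix a smooth function $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We choose $\varepsilon>0$ so that the sets $\{r\le3\varepsilon\}$ are disjoint and the terms $O(\rho^2)$ below are small on them. We choose $R\ge3$ so that the terms $O(t^4r^{-4})$ are small for $r\ge Rt$. Finally $t>0$ is small in terms of $\varepsilon$ and $R$. We denote by $\omega_Z$ the K\"ahler form of a stratum $Z$.

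\subsection{Fixed curves}

\begin{prop}\label{prop:curve}
For each curve $Z$ there is a closed $4$-form $\Phi_Z$ on $X\setminus Z$, which extends smoothly to $\hat U_Z$ and equals $\Phi$ for $r\ge2\varepsilon$, such that:
\begin{enumerate}
\item[(i)] $\Theta(\Phi_Z)$ is defined, and its metric is bounded at scale $\rho$;
\item[(ii)] $\Phi_Z-\Phi=O(t^6r^{-6})$ for $r\ge2t$, and $\cN(\Phi_Z)=O(t^6\rho^{-4})$;
\item[(iii)] the restriction of $\Phi_Z$ to $E_Z$ has class $\frac12([\omega_Z]+\pi t^2h)^2$.
\end{enumerate}
The group $\Gamma$ permutes the forms $\Phi_Z$.
\end{prop}

\begin{proof}
Let $r$ be the norm on $N$. The parallel section $\eta'\wedge\bar\eta''$ of $K_Z\otimes\det N^*$ defines a holomorphic volume form $\Omega$ on $N$, and therefore on $\hat U_Z$. Let $\omega^V_t$ be the form $\omega_{3,t}$ on the fibres, extended by zero on the horizontal spaces. Then
\[\Psi_t=\tfrac12(\omega_Z+\omega_t^V)^2+\re\Omega\]
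is a Cayley form, on $\hat U_Z$ for $t>0$ and on $U_Z$ for $t=0$. Its metric is bounded at scale $\rho$.

Compute in a holomorphic frame of $N$ which is unitary to first order at a given point. Since $r^2u_t'(r^2)=\rho^2$, we find
\[dd^cu_t(r^2)=\omega_t^V+\rho^2\kappa.\]
Here $r^2\kappa$ is the horizontal part of $dd^cr^2$, so $\kappa$ is a multiple of $\omega_Z$ by a smooth function on $\IP(N)$. As $Z$ is a curve, $\kappa^2=\kappa\wedge\omega_Z=0$. We obtain closed forms
\[\Xi_t=\tfrac12\bigl(\omega_Z+dd^cu_t(r^2)\bigr)^2+\re\Omega=\Psi_t+\rho^2\kappa\wedge\omega^V_t.\]
For $r>0$ we have $\Xi_t-\Xi_0=d\theta$, where
\[\theta=\tfrac12\,d^cv_t(r^2)\wedge\bigl(2\omega_Z+dd^cu_t(r^2)+dd^cr^2\bigr),\]
and $\theta=O(t^6r^{-5})$ for $r\ge t$.

The curve $Z$ is totally geodesic. By the Jacobi equation, the differential of the normal exponential map therefore agrees with parallel transport along normal geodesics, up to terms of order $r^2$. Since $\Phi$ is parallel, (\ref{eq:flip}) shows that $\Phi-\Psi_0$ vanishes to order two along $Z$. The same holds for $\Phi-\Xi_0$. Hence $\Phi-\Xi_0=d\beta$, where $\beta$ vanishes to order three. Define
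\[\Phi_Z=\Phi+d\bigl(\vartheta(r/\varepsilon)\theta\bigr)-d\bigl(\vartheta(r/t)\beta\bigr).\]
For $r\le t$ this is $\Xi_t$, which proves smoothness and (iii). For $r\le2\varepsilon$ we have $\Phi_Z=\Psi_t+O(\rho^2)$. This gives (i), and also the estimate of $\cN(\Phi_Z)$ for $r\le Rt$. The estimate of $\Phi_Z-\Phi$ follows from that of $\theta$, and it bounds $\cN(\Phi_Z)$ for $r\ge\varepsilon$. In the remaining region $Rt\le r\le\varepsilon$,
\[\Phi_Z=\Psi_0+(\Psi_t-\Psi_0)+(\Phi-\Psi_0)+\kappa\wedge(\rho^2\omega_t^V-r^2\omega_0^V).\]
The last three terms are $O(t^6r^{-6})$, $O(r^2)$ and $O(t^6r^{-4})$. As $\Psi_0$, $\Psi_t$ and $\Phi$ are Cayley forms, Lemma \ref{lem:defect} gives $\cN(\Phi_Z)=O(t^6r^{-4})$.

The forms $\theta$ and $\beta$ are canonical, and do not change if the $\SU(4)$-structure is conjugated. This proves the last assertion.
\end{proof}

\subsection{Real loci}
Let $\tau\in\Gamma$ be an antiholomorphic involution with fixed locus $L\neq\emptyset$. In this subsection $X$ has the complex structure $J$ attached to $\tau$. We write $\omega=\omega_J$ and $\Omega=\frac12(\omega_K+i\omega_I)^2$. Let $X_\tau$ be the crepant resolution of $X/\langle\tau\rangle$, with exceptional divisor $E$. Both $\Omega$ and $\omega^4$ extend to nowhere vanishing forms on $X_\tau$. We need to control the Ricci-flat metrics of $X_\tau$ near the orbifold limit. We do so by the usual gluing method, for which see \cite{donaldson} in the case of Kummer surfaces.

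\begin{prop}\label{prop:real}
For small $t$ the class $[\omega]-\frac\pi2t^2[E]$ contains a K\"ahler form $\tilde\omega_t$, bounded at scale $\rho$, such that
\[\tilde\omega_t^4=c_t^2\,\omega^4,\qquad c_t=1+O(t^4),\qquad\tilde\omega_t-\omega=O(t^4r^{-4})\ \text{ for }r\ge2t,\]
where $c_t$ is a positive constant.
\end{prop}

\begin{proof}
\emph{Step 1: the approximate solution.} Near $L$ we use holomorphic coordinates $(z,w)\in\IC^2\times\IC^2$ with $\tau(z,w)=(z,-w)$. Call a function \emph{tame} if it is locally a smooth function of $z$ and of the products $w_iw_j$. This does not depend on the coordinates, and tame functions are smooth both on $X$ and on $X_\tau$. Using bump functions of $z$, we choose a tame partition of unity $\lambda_\nu$ on a thin neighbourhood of $L$, subordinate to such charts.

Let $K_\nu$ be an invariant potential for $\omega$ in the $\nu$-th chart, and expand it in $w$. It is the sum of a tame function, a Hermitian form $H_\nu(z;w)$ in $w$, and a function vanishing to order four along $L$. The form $H_\nu$ is the metric of the normal bundle, so two of these forms agree up to terms of order four along $L$. Put $r^2=\sum\lambda_\nu H_\nu$. Then $K_\nu-r^2$ is tame up to a term $e_\nu$ vanishing to order four. The differences $e_\nu-e_{\nu'}$ are tame, because $K_\nu-K_{\nu'}$ is invariant and pluriharmonic. So $e=\sum\lambda_\nu e_\nu$ vanishes to order four along $L$, and
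\[K-r^2-e\ \text{ is tame, for every invariant local potential }K.\]
A change of coordinates multiplies $w$ by a matrix of invariant holomorphic functions. Therefore $r^2=|w|^2(1+G)$, where $1+G$ is a smooth positive function of $z$, of the $w_iw_j$ and of $[w]\in\IP^1$. In particular, if $\zeta$ is a local equation of $E$, then $r^4/|\zeta|^2$ is smooth and positive on $X_\tau$. Define
\[\omega_t=\omega+dd^c\bigl(\vartheta(r/\varepsilon)v_t(r^2)-\vartheta(r/t)e\bigr).\]
For $r\le t$ this form has potential $(K-r^2-e)+u_t(r^2)$, which is $t^2\log|\zeta|$ plus a smooth function. So $\omega_t$ is smooth on $X_\tau$. By the Poincar\'e--Lelong formula its class is the one in the statement.

We estimate $\omega_t$ near a point with $r\le2\varepsilon$. Take equivariant K\"ahler normal coordinates centred at the nearest point of $L$, so that $K-|z|^2-|w|^2$ vanishes to order four at the origin. The estimates are uniform in the centre because $L$ is compact. Let $\omega^0_t=dd^c(|z|^2+u_t(|w|^2))$ be the product of the flat and Eguchi--Hanson metrics. Near our point $z=O(\rho)$, $w_iw_j=O(\rho^2)$, and smooth functions of $[w]$ are $O(1)$. Taylor's formula in the variables $z$ and $w_iw_j$ gives
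\[G=O(\rho^2),\qquad K-r^2-e=|z|^2+O(\rho^4),\qquad\omega^4=(1+O(\rho^2))(\omega^0_0)^4.\]
Moreover $(1-\vartheta(r/t))e=O(\rho^4)$, and
\[u_t(r^2)-u_t(|w|^2)=\int_0^{\log(1+G)}\bigl(\exp(2s)|w|^4+t^4\bigr)^{1/2}ds=O(\rho^4).\]
Hence $\omega_t=\omega_t^0+O(\rho^2)$. It follows that $\omega_t$ is a K\"ahler form, bounded at scale $\rho$.

Define $f$ by $\omega^4=(1+f)\omega_t^4$. We claim that
\begin{equation}\label{eq:f}
f=O(t^4\rho^{-2}).
\end{equation}
Since $(\omega^0_t)^4=(\omega_0^0)^4$, we have $f=O(\rho^2)$, which suffices for $r\le2t$. The claim is clear for $r\ge\varepsilon$. For $2t\le r\le\varepsilon$ we have $v_t(r^2)-v_t(|w|^2)=O(t^4)$, so
\[\omega_t=\omega_0^0+x+y+O(t^4r^{-2}),\]
with $x=\omega_t^0-\omega_0^0=O(t^4r^{-4})$ and $y=\omega-\omega_0^0=O(r^2)$. In $(\omega_0^0+x+y)^4-(\omega_0^0+y)^4$ the terms without $y$ cancel, and all the others contain both $x$ and $y$. This proves (\ref{eq:f}).

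\smallskip
\emph{Step 2: the linear estimate.} Put $\|\psi\|_{j,\delta}=\sup_x\rho(x)^\delta\|\psi\|_{C^{j,1/2}(B_x)}$, and let $\Delta=\operatorname{div}\operatorname{grad}$ be the Laplacian of $\omega_t$. We show that, for small $t$ and for $\psi$ of mean zero,
\begin{equation}\label{eq:linear}
\|\psi\|_{2,1}\le C\|\Delta\psi\|_{0,3}.
\end{equation}
By the Schauder estimates it is enough to bound $\sup\rho|\psi|$ by a multiple of $\sup\rho^3|\Delta\psi|$.

On functions of $\rho$, the Eguchi--Hanson Laplacian is $\rho^{-3}\partial_\rho\bigl((\rho^3-t^4\rho^{-1})\partial_\rho\bigr)$. Hence, for $r\le\varepsilon$,
\[\Delta\rho^{-1}=-\rho^{-3}(1+3t^4\rho^{-4})+O(\rho^{-1})\le-\tfrac12\rho^{-3}.\]
On this region the maximum principle gives
\begin{equation}\label{eq:max}
|\psi|\le2\rho^{-1}\sup\rho^3|\Delta\psi|+\max_{r=\varepsilon}|\psi|.
\end{equation}
If (\ref{eq:linear}) fails, there are $t_n\to0$ and functions $\psi_n$ of mean zero with $\sup\rho|\psi_n|=1$ and $\sup\rho^3|\Delta\psi_n|\to0$. A subsequence converges locally uniformly on $X\setminus L$ to a harmonic function, which is bounded by (\ref{eq:max}). Since $L$ has codimension four, the limit extends harmonically to $X$, so it is constant. It has mean zero by dominated convergence, because $r^{-1}$ is integrable. Thus $\psi_n\to0$ uniformly on $\{r\ge\varepsilon\}$. Now (\ref{eq:max}) gives $\sup\rho|\psi_n|\to0$, a contradiction.

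The integral of $\rho^{-3}$ is bounded independently of $t$. So every $F$ can be written uniquely as $\frac14\Delta\psi+b$, with $\psi$ of mean zero and $b\in\IR$, and $\|\psi\|_{2,1}+|b|\le C\|F\|_{0,3}$.

\smallskip
\emph{Step 3: the exact solution.} The equation $(\omega_t+dd^c\psi)^4=(1-b)\omega^4$ reads
\[\tfrac14\Delta\psi+b=(1-b)f-Q(\psi),\]
where $Q$ collects the terms of degree at least two in $dd^c\psi$. By (\ref{eq:f}) we have $\|f\|_{0,3}\le Ct^4$. Since $\rho\ge t$, for functions of norm at most $t^3$ we have
\[\|Q(\psi)-Q(\psi')\|_{0,3}\le Ct^{-3}\bigl(\|\psi\|_{2,1}+\|\psi'\|_{2,1}\bigr)\|\psi-\psi'\|_{2,1}.\]
By Step 2 and the contraction principle there is a solution with $\|\psi\|_{2,1}+|b|\le C't^4$. Elliptic regularity on the balls $B_x$ shows that $\psi$ is smooth and $dd^c\psi=O(t^4\rho^{-3})$, which is $O(t)$. We take $\tilde\omega_t=\omega_t+dd^c\psi$ and $c_t=\sqrt{1-b}$.
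\end{proof}

It follows that
\[\Phi_\tau=\tfrac12\tilde\omega_t^2+c_t\re\Omega\]
is a closed Cayley form on $X_\tau$. By (\ref{eq:Phi}) it satisfies $\Phi_\tau-\Phi=O(t^4r^{-4})$ for $r\ge2t$. For each component $Z$ of $L$, its restriction to $E_Z$ has class $\frac12([\omega_Z]+\pi t^2h)^2$. A Ricci-flat K\"ahler form is unique in its class, so $\Phi_\tau$ is independent of the choices made, including the sign of $J$. Hence $\Gamma$ permutes the forms $\Phi_\tau$.

\subsection{Adding the deformations}
The deformation attached to one involution does not vanish near the other strata. We transfer it to their resolutions as follows.

\begin{lemma}\label{lem:flat}
Let $\alpha$ be a closed $\Gamma_Z$-invariant form on $U_Z$. Suppose that $\|\alpha\|_{C^j}\le C_j\lambda$ for all $j$, where $\lambda>0$ is a number. Then there is a closed invariant form $\alpha^\flat=O(\lambda)$ on $\hat U_Z$ which equals $\alpha$ for $r\ge3t$.
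\end{lemma}

\begin{proof}
We use a retraction $p$ onto $Z$ which is smooth both on $U_Z$ and on $\hat U_Z$. For a curve we take the bundle projection. For a real stratum we embed $Z$ in a Euclidean space, average the maps $(z,w)\mapsto(z,0)$ with the functions $\lambda_\nu$, and project back to $Z$; the components of this map are tame. In both cases $p^*(\alpha|_Z)=O(\lambda)$ on $\hat U_Z$.

Write $\alpha-p^*(\alpha|_Z)=d\beta$, where $\beta$ is $\mu_k$-invariant and vanishes along $Z$. Then $\beta=O(\lambda r)$ for $r\ge t$. The form $\alpha-d(\vartheta(r/t)\beta)$ is $O(\lambda)$ and equals $p^*(\alpha|_Z)$ for $r\le t$. We let $\alpha^\flat$ be its average over $\Gamma_Z$.
\end{proof}

\begin{theorem}\label{thm:existence}
Let $\Gamma$ be admissible. For all small $t>0$ the manifold $M$ carries a closed Cayley form $\tilde\Phi_t$. As $t\to0$, these forms converge to $\Phi$ uniformly on compact subsets of the smooth locus of $X/\Gamma$.
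\end{theorem}

\begin{proof}
Let $i$ run over the curves and over the antiholomorphic involutions of $\Gamma$ with fixed points. The form
\[\Phi+\sum_i(\Phi_i-\Phi)\]
is closed and $\Gamma$-invariant on the complement of the strata. Near a stratum $Z$ belonging to the index $i$, it equals $\Phi_i+\alpha$ with $\alpha=\sum_{j\ne i}(\Phi_j-\Phi)$. The form $\alpha$ satisfies the hypotheses of Lemma \ref{lem:flat} with $\lambda=t^4$. Replace $\alpha$ by $\alpha^\flat$ for one stratum in each orbit, and extend equivariantly. We obtain a closed form $\Phi_t$ on $M$. It equals $\Phi_i+O(t^4)$ near $Z$, and $\Phi+O(t^4)$ away from the strata. So $\Theta(\Phi_t)$ is defined and its metric is bounded at scale $\rho$.

We estimate $\phi=\cN(\Phi_t)$ with Lemma \ref{lem:defect}. Outside the sets $\{r\le2\varepsilon\}$ every $\Phi_j$ is a Cayley form, equal to $\Phi+O(t^4)$. Hence $\phi=O(t^8)$ there. For the same reason $\cN(\Phi+\alpha)=O(t^8)$ near $Z$. For $Rt\le r\le2\varepsilon$, the second estimate of the lemma gives
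\[\phi=\cN(\Phi_i)+\cN(\Phi+\alpha)+O(t^8r^{-4}).\]
For $r\le Rt$ the first estimate gives $\phi=\cN(\Phi_i)+O(t^4)$. Therefore
\[\phi=O(t^6\rho^{-4})\ \text{ near a curve},\qquad\phi=O(t^8\rho^{-4})\ \text{ near a real stratum}.\]
The volume element transverse to a stratum is comparable to $r^{2k-1}dr$. A curve thus contributes at most $Ct^5$ to $\|\phi\|_{L^2}$ and $Ct^{8/5}$ to $\|d\phi\|_{L^{10}}$. A real stratum contributes at most $Ct^6$ and $Ct^{17/5}$. Theorem \ref{thm:joyce} applies to $\Psi=\Theta(\Phi_t)$ and $\phi$. It gives a closed Cayley form $\tilde\Phi_t$ with $\|\tilde\Phi_t-\Phi_t\|_{C^0}\le Ct^{1/2}$.
\end{proof}

\subsection{The holonomy group}

\begin{prop}\label{prop:holonomy}
Suppose that $\Gamma$ is generated by the stabilizers of points, and that the quadratic form $\alpha\mapsto\int_X\alpha^2\wedge\Phi$ is negative definite on $H^2(X)^\Gamma$. Then, for small $t$, the metric of $\tilde\Phi_t$ has holonomy $\Spin(7)$.
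\end{prop}

\begin{proof}
The manifold $M$ is simply connected. By Theorem \ref{thm:hol}, it suffices to prove that $B_t(\alpha,\alpha')=\int_M\alpha\wedge\alpha'\wedge\tilde\Phi_t$ is negative definite on $H^2(M)$.

Represent a basis of $H^2(X)^\Gamma$ by invariant closed forms $\alpha_m$. Lemma \ref{lem:flat} turns them into uniformly bounded closed forms $\alpha_m^\flat$ on $M$, and
\[B_t(\alpha_m^\flat,\alpha_n^\flat)\longrightarrow\frac1{|\Gamma|}\int_X\alpha_m\wedge\alpha_n\wedge\Phi.\]
For each orbit of strata on whose normal bundle $\Gamma_Z$ acts linearly, the image of $E_Z$ defines a class $\delta_Z\in H^2(M)$. Different divisors are disjoint, so these classes are orthogonal to each other. The volume of $E_Z$ is comparable to $t^{2k-2}$, hence $|B_t(\delta_Z,\alpha_m^\flat)|\le Ct^{2k-2}$.

A fixed form representing $h$ on $E_Z$ has norm at most $Ct^{-2}$. Moreover $\tilde\Phi_t-\Phi_i$ tends uniformly to zero on $E_Z$. So, up to a positive factor independent of $t$,
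\[B_t(\delta_Z,\delta_Z)=-\frac k2\int_{E_Z}h\,([\omega_Z]+\pi t^2h)^2+o(t^{2k-4})=-(C_Z+o(1))\,t^{2k-4}.\]
Here $C_Z=\int_Z\omega_Z^2$ if $k=2$, and $C_Z=3\pi\int_Z\omega_Z$ if $k=3$. Thus the Gram matrix of the classes $\alpha_m^\flat$ and $t^{2-k}\delta_Z$ converges to a negative definite matrix. By Proposition \ref{prop:topology} the number of these classes is $b_2(M)$, so they form a basis for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Normalize the Beauville--Bogomolov--Fujiki form $q$ so that $\omega_I,\omega_J,\omega_K$ are orthonormal. By the Fujiki relation, $\int_X\alpha^2\wedge\Phi$ is a positive multiple of
\[q(\alpha)+2q(\alpha,\omega_J)^2+2q(\alpha,\omega_K)^2-2q(\alpha,\omega_I)^2.\]
A class invariant under a non-symplectic automorphism is orthogonal to $\omega_J$ and $\omega_K$. Write it as $x\omega_I+\alpha_0$, with $\alpha_0$ orthogonal to all three K\"ahler classes. The expression above becomes $q(\alpha_0)-x^2$. This is negative definite because $q$ has signature $(3,b_2(X)-3)$. We conclude by Theorem \ref{thm:existence} and Proposition \ref{prop:holonomy}.
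\end{proof}

\section{Examples}\label{sec:examples}

We now exhibit admissible groups in the three cases announced in the introduction. The invariants of the resulting manifolds are collected in Appendix \ref{app:table}.

\subsection{Fano varieties of lines}
The automorphism of Theorem \ref{thm:cubic} is one of those studied in \cite[\S6.2]{bcs}. We recompute the facts that we need.

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
The equation of $Y$ has the form
\[f(x_0,x_1,x_2)+g(x_3,x_4)+x_5^3+x_5(x_3\ell+x_4\ell')=0,\]
where $\ell,\ell'$ are linear in $x_0,x_1,x_2$. Since $Y$ is smooth, $f$ defines a smooth plane cubic $C$ and $g$ defines three distinct points $p_1,p_2,p_3$. Together they form the fixed locus of $\sigma$ on $Y$. An invariant line on $Y$ is spanned by two fixed points, so it joins a point of $C$ to some $p_i$. Conversely, every such line lies on $Y$. Hence the fixed locus on $X=F(Y)$ consists of three disjoint copies of $C$.

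By \cite{bd}, $X$ is of $K3^{[2]}$-type, and its primitive second cohomology is equivariantly isomorphic to the primitive fourth cohomology of $Y$. The action on cohomology is constant in our connected family, so we compute it for the Fermat cubic, using Griffiths residues. On $H^{3,1}(Y)$ the eigenvalue is $\det\sigma=\xi$. A basis of $H^{2,2}_{\mathrm{prim}}(Y)$ is indexed by the twenty square-free cubic monomials, and a monomial of weight $j$ gives the eigenvalue $\xi^{j+1}$. There are $7,7,6$ monomials of weights $0,1,2$ modulo $3$. So $\sigma$ is non-symplectic, and the eigenvalues $1,\xi,\xi^2$ have multiplicities $7,8,8$ on $H^2(X)$.

Theorem \ref{thm:main} therefore applies to $\Gamma=\langle\sigma\rangle$. We have $H^3(X)=0$ and $H^4(X)=\mathrm{Sym}^2H^2(X)$, whose invariant part has dimension $28+64=92$. By Proposition \ref{prop:topology}, each elliptic curve adds $(1,2,2)$ to $(b_2,b_3,b_4)$. The total is $(7,0,92)+3(1,2,2)=(10,6,98)$.
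\end{proof}

\begin{rem}
The holonomy can be checked independently. The space $H^2_+\otimes H^2_-$ is a maximal negative subspace of $H^4(X)$, and its invariant part has dimension $6+7+7=20$. Each curve adds a hyperbolic plane to $H^4$, because a fibre $\IP^2$ has square zero. Thus $b_4^-(M)=23$ and $\sign(M)=52$. This gives $48\hat A(M)=3\sign(M)-\chi(M)=48$, which characterizes holonomy $\Spin(7)$ by \cite[Theorem C]{j96}.

The moduli space of such metrics on $M$ has dimension $1+b_4^-=24$ by \cite[Theorem D]{j96}. This agrees with a count of real parameters: $14$ for the cubic fourfold, $7$ for the invariant K\"ahler class, and $3$ for the sizes of the exceptional divisors.
\end{rem}

\subsection{A real Enriques fourfold}
Let $C=\IC/\IZ[\xi]$ and $c=(1+2\xi)/3\in C$. Then $c\ne0$, $3c=0$, $\xi c=c$ and $\bar c=-c$. On $A=C\times C$ define
\[\sigma(x,y)=(x+c,\xi y),\qquad\tau(x,y)=(\bar x,-\bar y).\]
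We have $\tau\sigma\tau=\sigma^{-1}$, so $\Gamma=\langle\sigma,\tau\rangle\cong\mathfrak S_3$. Let $X$ be the fibre over $(0,c)$ of the summation map $A^{[3]}\to A$. It is a generalized Kummer fourfold, and it is preserved by $\Gamma$.

The automorphism $\sigma$ is non-symplectic and acts freely on $A$. A $\sigma$-invariant subscheme of length three is therefore an orbit, and the sum of an orbit has second coordinate $0\ne c$. Hence $\sigma$ acts freely on $X$. The quotient $X/\langle\sigma\rangle$ is an Enriques fourfold of the kind found in \cite{bns} and \cite{os}. It follows that $\Gamma$ is admissible.

\begin{lemma}\label{lem:L}
The fixed locus $L$ of $\tau$ on $X$ is connected, with $b_1(L)=0$ and $\chi(L)=12$.
\end{lemma}

\begin{proof}
Each of the maps $x\mapsto\pm\bar x$ fixes a single circle in $C$. So $T=A^\tau$ is a connected real $2$-torus. It contains $(0,c)$, and after translating by an element of $T$ we may assume that $X$ is the fibre over $0$. We divide $L$ into four subsets.
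\begin{itemize}
\item $U$ consists of the triples of distinct points of $T$ with sum zero. Identify the group $T$ with a smooth plane cubic. Then $U$ is the complement of the dual curve in the dual plane. The dual curve is irreducible and homeomorphic to $T$. So $U$ is connected, $H^1(U)=0$ and $\chi(U)=3$.
\item $U'$ consists of the triples $\{x,\tau x,-x-\tau x\}$ with $x\notin T$. It is the connected manifold $(A\setminus T)/\langle\tau\rangle$.
\item $W$ consists of the unions of a real subscheme of length two at $x\in T$ with the point $-2x\neq x$. It is the connected manifold $(T\setminus T[3])\times\IR\IP^1$.
\item $P$ consists of the real subschemes supported at one of the nine points of $T[3]$. At each point the curvilinear ones form an affine line bundle over $\IR\IP^1$, and there is exactly one other.
\end{itemize}
Adding the Euler characteristics with compact support, we get $\chi(L)=3+0+0+9=12$.

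The set $P$ has codimension two in the $4$-manifold $L$, so $H^j(L)$ injects into $H^j(L\setminus P)$ for $j\le1$. In $L\setminus P$, the hypersurface $W$ has $U$ on one side and $U'$ on the other. Thus $L$ is connected.

The space $A\setminus T$ is the product of $T$ with a punctured torus, so $H^1(A\setminus T)=H^1(A)$. Hence $H^1(U')=H^1(A)^\tau\cong H^1(T)$. Pushing $W$ into $U'$ gives a map $H^1(U')\to H^1(W)$. It is the pullback along $W\to T$, so it is injective. Since $W$ is connected and $H^1(U)=0$, the Mayer--Vietoris sequence gives $H^1(L\setminus P)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kummer}]
The three involutions of $\Gamma$ have fixed points and generate $\Gamma$, so Theorem \ref{thm:main} applies. There is one orbit of strata, and $\Gamma_L=\langle\tau\rangle$. By \cite{gs} we have $\chi(X)=108$, and the Hilbert--Chow morphism gives natural decompositions
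\[H^2(X)=H^2(A)\oplus H^0(A)(-1),\qquad H^3(X)=H^3(A)\oplus H^1(A)(-1).\]
The Tate twist changes the sign of the action of $\tau$.

The $\sigma$-invariant part of $H^2(X)$ is spanned by three divisor classes, on which $\tau$ acts as $-1$. Hence $H^2(X)^\Gamma=0$. The $\sigma$-invariant part of $H^3(X)$ consists of two copies of $H^1$ of the first factor $C$. On each of them $\tau$ has eigenvalues $1$ and $-1$, so $\dim H^3(X)^\Gamma=2$. Proposition \ref{prop:topology} and Lemma \ref{lem:L} give $b_2(M)=1$, $b_3(M)=2$ and
\[\chi(M)=\tfrac16(108+3\cdot12)+12=36.\]
Since $\chi=2+2b_2-2b_3+b_4$, we obtain $b_4(M)=36$.
\end{proof}

\subsection{Products of $K3$ surfaces}
Let $V_a$ be the connected sum of $a$ real projective planes, and $\Sigma_g$ the closed orientable surface of genus $g$. We use three facts from real algebraic geometry; see \cite{dk} for the first and the survey \cite{dksurvey} for all of them.
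\begin{itemize}
\item For $2\le a\le10$ there is a real Enriques surface with real locus $V_a\sqcup V_{12-a}$. Its real structure lifts to two commuting real structures on the $K3$ cover.
\item The real locus of a $K3$ surface has at most one component which is not a sphere, unless it consists of two tori.
\item For $1\le l\le10$ there is a smooth real plane sextic whose real locus consists of $l$ ovals lying outside each other.
\end{itemize}
The real locus of a $K3$ surface is oriented by the holomorphic $2$-form. A non-symplectic involution commuting with the real structure reverses this orientation.

\begin{proof}[Proof of Theorem \ref{thm:products}]
Let $S$ be the $K3$ cover of an Enriques surface as above. Let $\iota$ be the deck involution, and let $c$, $\iota c$ be the two real structures. The preimages of $V_a$ and $V_{12-a}$ are $\Sigma_{a-1}$ and $\Sigma_{11-a}$. Neither is a sphere and they are not both tori, so they belong to different real structures. We may assume
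\[S^c=\Sigma_{a-1},\qquad S^{\iota c}=\Sigma_{11-a}.\]
Let $S'$ be the double plane branched along a sextic as above, with deck involution $\iota'$. One lift $c'$ of complex conjugation fixes $l$ spheres, lying over the interiors of the ovals. The other lift $\iota'c'$ fixes a connected surface of Euler characteristic $2(1-l)$, that is, $\Sigma_l$.

Put $X=S\times S'$, $\sigma=(\iota,\iota')$, $\tau=(c,c')$ and $\Gamma=\langle\sigma,\tau\rangle\cong(\IZ/2\IZ)^2$. Choose invariant Ricci-flat metrics on the two factors. Choose the phases of their normalized $2$-forms so that their sum $\eta$ satisfies $\tau^*\eta=\bar\eta$. Then $\sigma^*\eta=-\eta$ and $\sigma$ acts freely, so $\Gamma$ is admissible. It is generated by $\tau$ and $\sigma\tau$, which both have fixed points.

The real locus of the Enriques surface has Euler characteristic $-8$. By the Lefschetz formula, $c$ has trace $-10$ on the ten-dimensional space $H^2(S)^\iota$, so it acts there as $-1$. Likewise $c'$ acts as $-1$ on $H^2(S')^{\iota'}=H^2(\IP^2)$. Hence $H^2(X)^\Gamma=0$. By Theorem \ref{thm:existence} and Proposition \ref{prop:holonomy}, the desingularization $M_{a,l}$ has metrics with holonomy $\Spin(7)$.

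The strata are $l$ copies of $\Sigma_{a-1}\times\Sigma_0$ and one copy of $\Sigma_{11-a}\times\Sigma_l$. The involution $\sigma$ preserves each of them. It is antilinear on the normal bundles, since it sends $J$ to $-J$. So in Proposition \ref{prop:topology} the strata contribute their $\sigma$-anti-invariant cohomology. This vanishes in degree zero. In degree one it has dimension $g+g'$ for $\Sigma_g\times\Sigma_{g'}$, because $\sigma$ reverses the orientation of both factors. Therefore
\[b_2=0,\qquad b_3=l(a-1)+(11-a)+l=a(l-1)+11.\]
Moreover,
\begin{align*}
\chi(M_{a,l})&=\tfrac14\cdot576+\tfrac34\bigl(2l(4-2a)+(2a-20)(2-2l)\bigr)\\
&=114+3a+6l(6-a).
\end{align*}
This determines $b_4$, and Theorem \ref{thm:hol} then gives the signature.

Finally, $b_3$ and $\chi$ determine $12l-a=\chi/3-38+2(b_3-11)$. Since $2\le a\le10$, this number determines $a$ and $l$.
\end{proof}

\appendix
\section{Invariants of the examples}\label{app:table}

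\begin{center}
\small
\begin{tabular}{c|c|c|c|c|c}
 & $b_2$ & $b_3$ & $b_4$ & $\chi$ & $\sign$\\
\hline
$K3^{[2]}$-type & $10$ & $6$ & $98$ & $108$ & $52$\\
Kummer type & $1$ & $2$ & $36$ & $36$ & $28$\\
\hline
$M_{10,6}$ & $0$ & $61$ & $120$ & $0$ & $16$\\
$M_{10,7}$ & $0$ & $71$ & $116$ & $-24$ & $8$\\
$M_{10,8}$ & $0$ & $81$ & $112$ & $-48$ & $0$\\
$M_{10,9}$ & $0$ & $91$ & $108$ & $-72$ & $-8$\\
$M_{10,10}$ & $0$ & $101$ & $104$ & $-96$ & $-16$
\end{tabular}
\end{center}

\end{document}
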